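\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\hess}{\mathrm{Hess~}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}

\title{Damping oscillatory integrals by the Hessian determinant up to a bounded error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Cutting off a two-dimensional oscillatory integral to the region where the Hessian determinant has a fixed size does not always restore the nondegenerate rate of decay. We show that it does so, for every polynomial phase and every real analytic phase, once a small bounded function is subtracted from the integrand. We find the optimal relation between the size of that function and the constant in the decay estimate. There is no hypothesis on the Newton polygon and no logarithmic loss, and for polynomials the constants depend on the phase only through its degree. We also determine the exact ranges of $p$, endpoints included, in which the associated convolution and multiplier operators obey the nondegenerate $L^p \to L^{p'}$ bounds. Strichartz estimates with Hessian weight follow.
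\end{abstract}

For oscillatory integral operators on the line, any degeneracy of a polynomial phase can be removed by a cutoff. Phong, Stein, and Sturm \cite{pss} showed that localizing the kernel $e^{i\lambda \Phi(x,y)}$ to the set where $\partial_x \partial_y \Phi \approx \epsilon$ produces an operator on $L^2([-1,1])$ of norm at most $C(\lambda \epsilon)^{-1/2}$, where $C$ depends on $\Phi$ only through its degree. Gressman \cite{gressman} asked whether this persists for translation-invariant operators on the plane. Let $\Phi$ be a real phase on $\R^2$, write $H := \det \hess \Phi$, fix $\chi \in C_c^\infty(\R \setminus \{0\})$ and an amplitude $\psi$, and set
\begin{equation} m := e^{i \lambda \Phi} \chi(\epsilon^{-1} H) \psi, \qquad \widehat m(\xi,\eta) := \int m(x,y) e^{i(x\xi + y \eta)} dx\,dy. \label{mdef} \end{equation}
The question is whether
\begin{equation} \| \widehat m \|_\infty \leq C \lambda^{-1} \epsilon^{-\frac12} \label{naive} \end{equation}
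for all $\lambda, \epsilon > 0$. Gressman proved \eqref{naive}, in some cases with an extra factor $\log(1/\epsilon)$, for analytic phases whose edge polynomials have gradient maps with only Whitney folds. He also observed that \eqref{naive} fails by a power for $\Phi = (y + x^2)^2$.

Damping by curvature goes back to Sogge and Stein \cite{ss}. The square root of the Hessian determinant, which is the weight corresponding to \eqref{naive}, gives optimal decay for large classes of phases in one variable (Kenig, Ponce, and Vega \cite{kpv}). The convex case is studied in \cite{cdmm,lo}. Decay estimates of this kind are wanted mainly for the $L^p$ inequalities they imply, and for general nonconvex phases Gressman's example closes that route. We show that the route reopens if \eqref{naive} is weakened slightly.

We work in either of the following settings.
\begin{itemize}
\item[(P)] $\Phi$ is a real polynomial of degree at most $d$ and $\psi \equiv 1$. Constants depend only on $d$ and $\chi$.
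\item[(A)] $\Phi$ is real analytic near the origin and $\psi \in C_c^\infty(U)$, where $U$ is a sufficiently small neighborhood of the origin determined by $\Phi$. Constants depend only on $\Phi$, $\chi$, and $\psi$.
\end{itemize}

\begin{theorem} \label{mainthm}
In either setting, for all $\lambda, \epsilon, \delta > 0$ the function \eqref{mdef} can be written as $m = m_0 + m_1$ with
\begin{equation} \|m_0\|_\infty \leq \delta, \qquad \| \widehat{m_1} \|_\infty \leq C \delta^{-\frac12} \lambda^{-1} \epsilon^{-\frac12}. \label{mainest} \end{equation}
The power $\delta^{-1/2}$ cannot be replaced by $\delta^{-a}$ for any $a < \frac12$.
\end{theorem}

If \eqref{naive} were true, interpolation would give $L^p \to L^{p'}$ bounds for all $1 \leq p \leq 2$, both for convolution with $m$ and for the Fourier multiplier operator $m(D)$. The next theorem says exactly which of these bounds survive. Its first part is the translation-invariant, two-dimensional form of the Phong--Stein--Sturm inequality.

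\begin{theorem} \label{lpthm}
In either setting, for all $\lambda, \epsilon > 0$,
\begin{align}
\| m * f \|_{p'} & \leq C (\lambda \epsilon^{\frac12})^{-\frac{2}{p'}} \|f\|_p, & 1 \leq p \leq \tfrac32, \label{convest} \\
\| m(D) f \|_{p'} & \leq C (\lambda \epsilon^{\frac12})^{1 - \frac{2}{p}} \|f\|_p, & \tfrac65 \leq p \leq 2. \label{multest}
\end{align}
For $\Phi = (y+x^2)^2$, each inequality fails in general at every other $p \in [1,2]$.
\end{theorem}

\begin{corollary} \label{strich}
In either setting, if $2 < q < 6$ and $\frac1r + \frac1q = \frac12$, then
\begin{equation} \big\| \, |H(D)|^{\frac{1}{2r}} \psi(D) e^{it\Phi(D)} f \big\|_{L^r_t L^q_x(\R \times \R^2)} \leq C_q \|f\|_2. \label{strichest} \end{equation}
\end{corollary}

The case $q = r = 4$ of \eqref{strichest} is the endpoint Stein--Tomas inequality for affine surface measure on the graph of $\Phi$. It was proved for homogeneous polynomials by Carbery, Kenig, and Ziesler \cite{ckz}, and mixed homogeneous phases were studied by Palle \cite{palle}. Li \cite{li} used decoupling to prove it for all smooth phases with an arbitrarily small power loss. He showed that some loss is necessary in that generality and left open whether it is needed for polynomials. Without the weight, the sharp exponents depend on the Newton polygon \cite{im}.

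Our results are confined to two variables. In $n$ variables the natural analogue of \eqref{mainest} has $\delta^{-(n-1)/2} \lambda^{-n/2} \epsilon^{-1/2}$ on the right (see Section \ref{conseq}). We have not been able to prove it for any $n \geq 3$.

The proof integrates in one variable at a time and never resolves the singularities of $\Phi$. Section \ref{tamesec} contains the general estimates. The main one, Proposition \ref{curveprop}, treats an oscillatory integral along a curve whose phase depends linearly on a frequency $\eta$. Such an integral can be too large, but at each point of the curve the offending values of $\eta$ lie in a few short intervals. Discarding them changes the original function only slightly in $L^\infty$. Section \ref{mainproof} shows that the Fourier transform of $m$ in $y$ consists of a stationary part, which satisfies \eqref{naive}, and a superposition of terms covered by Proposition \ref{curveprop}. Section \ref{conseq} proves Corollary \ref{strich} and the sharpness assertions.

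Several ingredients are borrowed. Playing a bound on a function against a bound on its Fourier transform is the method of Tomas and Stein \cite{tomas,stein}. The use of o-minimality, with the phase as variable of integration, follows Basu, Guo, Zhang, and Zorin-Kranich \cite{bgzz}. Measuring local scales by distances to complex roots is in the spirit of Phong and Stein \cite{ps}.

\section{Subanalytic Oscillatory Integral Analysis}
\label{tamesec}

Our functions depend on auxiliary parameters (such as $\lambda$, $\epsilon$, the frequencies, and the coefficients of $\Phi$) as well as on their displayed variables. We call a function or set \emph{tame} if it is globally subanalytic in the variables and parameters jointly. For a complex-valued function this refers to the real and imaginary parts. Semialgebraic functions are tame, and so are analytic functions restricted to compact boxes.

Tameness is preserved by algebraic operations, composition, differentiation, and first-order definitions. A tame subset of $\R$ is a union of boundedly many points and intervals, and a real tame function of one variable is $C^2$ and monotone between boundedly many points. See \cite{vdd} for these facts. The constants implicit in $\lesssim$, $\approx$, and ``boundedly many'' may depend on the tame families involved, but never on the values of the parameters.

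\subsection{One-dimensional analysis}

\begin{lemma} \label{logder}
Let $g$ be a real tame function on $\R$. For each value of the parameters there is a nonempty set $Z$ of boundedly many points such that, on each component of $\R \setminus Z$, the function $g$ is $C^2$ and monotone and
\[ |g'(t)| \lesssim \frac{|g(t)|}{\dist(t,Z)}. \]
\end{lemma}

\begin{proof}
We use the preparation theorem for globally subanalytic functions of Lion and Rolin \cite{lr}. It partitions the space of parameters and $t$ into finitely many cells. On each cell that is open in the $t$ direction, $t \neq \vartheta$ and
\[ g = c \, |t - \vartheta|^{\alpha} \, V \big( b_1 |t-\vartheta|^{\alpha_1}, \ldots, b_k |t - \vartheta|^{\alpha_k} \big). \]
Here $c, \vartheta, b_i$ depend only on the parameters, the exponents are fixed rational numbers, the arguments of $V$ are bounded, and $V$ is analytic and nonvanishing near the closure of their range. Differentiating gives $|(t - \vartheta) g'| \lesssim |g|$. Let $Z$ consist of $0$, the centers $\vartheta$, the endpoints of the cells, and the points where monotonicity changes.
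\end{proof}

The conclusion survives enlarging $Z$, so one set serves for finitely many functions at once. Functions defined on a subset of $\R$ are extended by zero. The next lemma is a version, uniform in tame families, of the damped estimate of \cite{kpv}.

\begin{lemma} \label{vdc}
Let $\Psi$, $\tau$, $A$ be tame functions on a bounded tame set $X \subset \R$, with $\Psi$ and $\tau$ real and $A$ integrable. Suppose that $|A| \leq |\Psi''|^{1/2}$ off a finite set and that $\tau \neq 0$ wherever $A \neq 0$. Then for all $k \in \R$,
\[ \left| \int_X e^{i \Psi} A \, |\tau|^{ik} dx \right| \lesssim 1 + |k|. \]
\end{lemma}

\begin{proof}
We may assume that $A$ is real and that $X$ is an interval on which $\Psi$ is $C^2$ and $\Psi'$ and $\tau$ do not vanish. (Where $\Psi$ is constant, $A = 0$.) Use $t = \Psi(x)$ as the variable, and put $g(t) := |\Psi'(x)|$ and $B := A/g$. The integral becomes $\int e^{it} B |\tau|^{ik} dt$. Choose $Z$ as in Lemma \ref{logder} for $g$, $B$, and $\tau$. Since $|\Psi''| = g |g'|$,
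\[ |B| \leq |g'/g|^{\frac12} \lesssim \dist(t,Z)^{-\frac12}. \]
The set where $\dist(t,Z) \leq 1$ therefore contributes $O(1)$. Its complement consists of boundedly many intervals. On each of them $B$ is bounded and monotone, and
\[ \big| B \, \partial_t |\tau|^{ik} \big| \lesssim |k| \, \dist(t,Z)^{-\frac32}. \]
So $B|\tau|^{ik}$ is bounded and has total variation $O(1+|k|)$, and an integration by parts finishes the proof.
\end{proof}

\subsection{An interpolation norm}

Both theorems will follow from a bound on a single norm. For $m \in L^\infty(\R^2)$, let $\|m\|_*$ be the least $K$ such that
\begin{align}
\Big| \int m \, G \Big| & \leq K \|G\|_1^{\frac13} \|\widehat G\|_1^{\frac23}, \label{na} \\
\Big| \int m \, (f * g) \Big| & \leq K \|f\|_{\frac32} \|g\|_{\frac32}, \label{nb} \\
\Big| \int m \, \widehat f \, \widehat g \Big| & \leq K \|f\|_{\frac65} \|g\|_{\frac65} \label{nc}
\end{align}
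for all Schwartz functions $G, f, g$. This norm satisfies Minkowski's integral inequality, and bounds for it pass to bounded pointwise limits. It is invariant under rotations and modulations, so $\|\psi m\|_* \lesssim \|\widehat \psi\|_1 \|m\|_*$. Replacing $m$ by $m(\cdot/a)$ multiplies it by $a^{4/3}$.

\begin{lemma} \label{interp}
Suppose that $m^z$, for $-1 < \re z \leq \frac12$, is a family of functions on $\R^2$ which at each point is continuous in $z$ and analytic in the open strip. If $\|m^z\|_\infty \leq K_0$ for all $z$ and $\|\widehat{m^z}\|_\infty \leq K_1$ for $\re z = \frac12$, then $\|m^0\|_* \lesssim K_0^{1/3} K_1^{2/3}$. In particular, for any $m$,
\begin{equation} \|m\|_* \lesssim \|m\|_\infty^{\frac13} \|\widehat m\|_\infty^{\frac23}. \label{basic} \end{equation}
\end{lemma}

\begin{proof}
The left sides of \eqref{na}, \eqref{nb}, \eqref{nc} are bounded by constant multiples of $\|m\|_\infty$ times
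\[ \|G\|_1, \qquad \|f\|_1 \|g\|_1, \qquad \|f\|_2 \|g\|_2, \]
respectively. They are also bounded by constant multiples of $\|\widehat m\|_\infty$ times
\[ \|\widehat G\|_1, \qquad \|f\|_2 \|g\|_2, \qquad \|f\|_1 \|g\|_1. \]
Apply the three lines theorem to the first expression, and Stein's interpolation theorem to the other two, on the strip $-1 + \sigma \leq \re z \leq \frac12$. The constants do not depend on $\sigma$. As $\sigma \to 0^+$ the interpolation parameter of $z = 0$ tends to $\frac23$, and the norms of fixed Schwartz functions converge.
\end{proof}

\subsection{Integrals along curves}

From now on $\zeta$ is a fixed even, piecewise polynomial $C^4$ function which equals $1$ on $[-1,1]$, vanishes outside $[-2,2]$, and takes values in $[0,1]$.

\begin{proposition} \label{curveprop}
Let $X \subset \R$ be a bounded tame set, and let $\gamma$ and $\ell > 0$ be real tame functions on $X$. Let $\phi$ be a real tame function, analytic near each point $(x,\gamma(x))$, and assume that at these points
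\begin{equation} |\det \hess \phi| \gtrsim 1, \qquad \ell^2 |\phi_{yy}| \lesssim 1. \label{curvehyp} \end{equation}
Write $s := \eta + \phi_y(x,\gamma(x))$. Let $A(x,\eta)$ be tame and $C^1$ in $\eta$, with
\begin{equation} |A| + |s \, \partial_\eta A| \leq \frac{\ell}{(1 + \ell |s|)^2}. \label{symbol} \end{equation}
Then the function
\[ m_A(x,y) := 1_X(x) \int e^{i \phi(x,\gamma(x)) + i \eta (\gamma(x) - y)} A(x,\eta) \, d\eta \]
satisfies $\|m_A\|_\infty + \|m_A\|_* \lesssim 1$.
\end{proposition}

\begin{proof}
For any amplitude $A$ integrable on $X \times \R$,
\begin{equation} \|m_A\|_\infty \leq \sup_x \int |A| \, d\eta, \qquad \widehat{m_A}(\xi,\eta) = 2\pi \int_X e^{i\Psi} A \, dx, \label{two} \end{equation}
where $\Psi(x) := \phi(x,\gamma(x)) + \eta \gamma(x) + \xi x$. The bound on $\|m_A\|_\infty$ is immediate from \eqref{symbol}.

Splitting $X$ into boundedly many pieces, we may assume that it is an interval on which $\gamma$ is $C^2$. Along the curve, define
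\[ p := \phi_y, \qquad q := \phi_{xx} + 2 \gamma' \phi_{xy} + (\gamma')^2 \phi_{yy}. \]
Then $p' = \phi_{xy} + \gamma' \phi_{yy}$, and direct calculation gives
\begin{equation} \Psi'' = q + s \gamma'', \qquad \det \hess \phi = q \, \phi_{yy} - (p')^2. \label{ident} \end{equation}
By \eqref{curvehyp}, at each point either $|q| \gtrsim \ell^2$ or $|p'| \gtrsim 1$. After a further splitting, one of these alternatives holds on all of $X$.

\medskip
\emph{First case: $|q| \gtrsim \ell^2$.} Put $\tau := \Psi''/q = 1 + s \gamma''/q$. On the support of $A (1 - \zeta(4\tau))$ we have $|\tau| \geq \frac14$, and hence $|A| \leq \ell \lesssim |\Psi''|^{1/2}$. By Lemma \ref{vdc}, \eqref{two}, and \eqref{basic}, this part of $A$ contributes $O(1)$ to $\|m_A\|_*$.

The remaining part is the value at $z = 0$ of the family
\[ A^z := (z+1) e^{z^2} |\tau|^z \zeta(4 \tau) A. \]
We check the hypotheses of Lemma \ref{interp} for $m_{A^z}$. Since $|\tau|^{1/2} |A| \lesssim |\tau q|^{1/2} = |\Psi''|^{1/2}$, Lemma \ref{vdc} shows that $\|\widehat{m_{A^z}}\|_\infty \lesssim 1$ when $\re z = \frac12$.

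To bound $m_{A^z}$ itself, fix $x$. If $\gamma''(x) = 0$, then $\tau \equiv 1$ and $A^z = 0$. Otherwise let $r := q/\gamma''$, so that $s = r(\tau - 1)$, and use $\tau$ in place of $\eta$ as the variable of integration. This gives
\[ |m_{A^z}(x,y)| = \left| (z+1) e^{z^2} \int |\tau|^z \theta(\tau) e^{iY\tau} d\tau \right|, \qquad \theta := r \, \zeta(4\tau) A, \]
for some real $Y$. The function $\theta$ is supported in $|\tau| \leq \frac12$, where $|s| \approx |r|$. Thus \eqref{symbol} yields
\[ |\theta| + |\theta'| \lesssim |s| \big( |A| + |s \, \partial_\eta A| \big) \leq 1. \]
Since $\re z > -1$, replacing $\theta$ by $\theta(0) 1_{[-1,1]}$ changes the integral by $O(1)$. It remains to note that
\[ \left| (z+1) \int_{-1}^1 |\tau|^z e^{iY\tau} d\tau \right| \lesssim (1 + |z|)^2 \]
uniformly in $Y$ and in $-1 < \re z \leq \frac12$. Indeed, let $\tau_0 := \min(1,|Y|^{-1})$. On $|\tau| \leq \tau_0$, replacing $e^{iY\tau}$ by $1$ changes the integral by $O(1)$, and $(z+1) \int_{-\tau_0}^{\tau_0} |\tau|^z d\tau = 2 \tau_0^{z+1}$. On $\tau_0 \leq |\tau| \leq 1$, one integration by parts bounds the integral by $O(1 + |z|)$. The factor $e^{z^2}$ absorbs the growth in $z$, so Lemma \ref{interp} applies.

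\medskip
\emph{Second case: $|p'| \gtrsim 1$.} Here no oscillation is used. The function $p$ is monotone, so we may regard $\ell$ as a tame function of $p$, extended by zero outside $p(X)$. Let $Z$ be the set given for this function by Lemma \ref{logder}, enlarged to contain the finite endpoints of $p(X)$. Put $\Delta(\eta) := \dist(-\eta,Z)$. Let $A_0$ be the restriction of $A$ to the set where $\ell \Delta \geq 1$. For $j \geq 1$, let $A_j$ be its restriction to the set where $2^{-j} \leq \ell \Delta < 2^{1-j}$.

For fixed $x$ and $j \geq 1$, the support of $A_j$ has measure $O(2^{-j}/\ell)$ in $\eta$, and $|A_j| \leq \ell$. Hence $\|m_{A_j}\|_\infty \lesssim 2^{-j}$, and this also holds for $j = 0$.

For fixed $\eta$, recalling that $s = p + \eta$, we have
\[ \int_X |A_j| \, dx \lesssim \int_{\ell(p) \Delta \geq 2^{-j}} \frac{\ell(p)}{(1 + \ell(p) |s|)^2} \, dp. \]
On the interval $|s| \leq \Delta/2$, Lemma \ref{logder} shows that $\ell(p) \approx \ell(-\eta)$, so this interval contributes $O(1)$. Where $|s| \geq \Delta/2$, the integrand is at most $\min(|s|^{-1}, 2^j \Delta s^{-2})$, which contributes $O(1+j)$. By \eqref{two} and \eqref{basic},
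\[ \|m_A\|_* \lesssim \sum_{j \geq 0} 2^{-\frac j3} (1+j)^{\frac23} \lesssim 1. \qedhere \]
\end{proof}

\section{Proof of Theorems \ref{mainthm} and \ref{lpthm}}
\label{mainproof}

Write $\kappa := \lambda \epsilon^{1/2}$. We will show that the function \eqref{mdef} satisfies
\begin{equation} \|m\|_* \lesssim \kappa^{-\frac23}. \label{goal} \end{equation}
This gives \eqref{convest} for $p = \frac32$ and \eqref{multest} for $p = \frac65$. The remaining cases follow by interpolating with the trivial ones, $p = 1$ and $p = 2$ respectively.

The bound \eqref{goal} also implies \eqref{mainest}. By \eqref{na} and the inequality $a^{1/3} b^{2/3} \leq a + b$,
\[ \Big| \int m G \Big| \leq \delta \|G\|_1 + C \delta^{-\frac12} \kappa^{-1} \|\widehat G\|_1. \]
Apply the Hahn--Banach theorem to the subspace of pairs $(G,\widehat G)$ in $L^1 \oplus L^1$. It gives functions $m_0$ and $k$ with $\|m_0\|_\infty \leq \delta$, $\|k\|_\infty \leq C \delta^{-1/2} \kappa^{-1}$, and $\int m G = \int m_0 G + \int k \widehat G$. Thus $m_1 := m - m_0$ equals $\widehat k$, and \eqref{mainest} follows by Fourier inversion.

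We begin the proof of \eqref{goal} with some reductions. Let $\chi_0 \in C_c^2(\R \setminus \{0\})$ be piecewise polynomial and equal to $1$ on the support of $\chi$. Then
\[ \chi(t) = \frac16 \int \chi^{(4)}(c) \, \chi_0(t) (t-c)_+^3 \, dc. \]
By Minkowski's inequality we may therefore assume that $\chi$ belongs to a tame family which is bounded in $C^2$ and supported in a fixed compact subset of $\R \setminus \{0\}$.

Next set $\phi(x,y) := \lambda \Phi(\kappa^{-1/2} x, \kappa^{-1/2} y)$ and $h := \det \hess \phi$, so that $h$ is the corresponding dilate of $H/\epsilon$. By the scaling of $\| \cdot \|_*$, it suffices to prove that
\begin{equation} \| e^{i\phi} a \|_* \lesssim 1, \qquad a := \chi(h) \, \zeta(2x/R) \, \zeta(2y/R). \label{goal2} \end{equation}
In setting (P), $R$ is a parameter which afterwards tends to infinity. In setting (A) we take $R = \kappa^{1/2} R_0$ for a small constant $R_0$, let $U := (-R_0/2,R_0/2)^2$, and afterwards multiply by $\psi$.

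For $|x| \leq R$ and $|y| \leq 2R$ we have factorizations
\begin{equation} h = c_1 u_1 \prod_i (y - z_i), \qquad \phi_{yy} = c_2 u_2 \prod_j (y - w_j). \label{factor} \end{equation}
Here $c_1, c_2$ and the boundedly many complex roots $z_i, w_j$ are tame functions of $x$, and the factors $u_1, u_2$ satisfy $|u_k| \approx 1$ and $|\partial_y^i u_k| \lesssim R^{-i}$ for $i \leq 3$. In setting (P) take $u_k = 1$, with no roots $w_j$ if $c_2 = 0$. In setting (A) we may assume $H \not\equiv 0$. After a rotation, neither $H$ nor $\Phi_{yy}$ vanishes identically on the $y$-axis, and \eqref{factor} is the Weierstrass preparation theorem.

\subsection{Local Scales}

We need a length $\rho$ at which the amplitude and the phase are smooth in $y$, and a number $L$ which measures how much the phase bends over that length. The point of the construction is that $\rho$ stops shrinking near a zero of $\phi_{yy}$ as soon as the phase is essentially linear.

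\begin{lemma} \label{scales}
There are tame functions $0 < \rho \leq R$ and $L \geq 1$, defined and smooth in $y$ wherever $h \neq 0$, and a constant $C_0$ with the following properties. The function $\rho$ is $1$-Lipschitz in $y$. If $(x,y)$ is in the support of $a$, then on the vertical interval $[y - \rho/2, y + \rho/2]$:
\begin{enumerate}
\item $|h| \approx 1$, the functions $\rho$ and $L$ change by bounded factors, and for $i \leq 2$,
\[ |\partial_y^i \rho| \lesssim \rho^{1-i}, \qquad |\partial_y^i L| \lesssim L \rho^{-i}, \qquad |\partial_y^i a| \lesssim \rho^{-i}; \]
\item $|\partial_y^i \phi| \lesssim L \rho^{-i}$ for $2 \leq i \leq 5$, and if $L(x,y) \geq C_0$ then $|\phi_{yy}| \approx L \rho^{-2}$.
\end{enumerate}
Moreover, for each $x$ the interval $|y| \leq R$ splits into boundedly many intervals, with a real number $\alpha$, a number $D > 0$, and a sign attached to each, all tame in $x$, such that:
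\begin{enumerate}
\setcounter{enumi}{2}
\item every point of such an interval in the support of $a$ has the form $y = \alpha \pm uD$ with $u \geq 0$, $\rho \approx (1+u) D$, and $L \gtrsim (1+u)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x$. If $c_2 \neq 0$, define $\nu(w) > 0$ for $w \in \C$ by
\[ |c_2| \, \nu(w)^2 \prod_j \big( \nu(w) + |w - w_j| \big) = 1. \]
The left side is increasing in $\nu$, so the triangle inequality gives $\nu(w') \leq \nu(w) + |w - w'|$. Move the roots away from the real axis by setting $\widetilde w_j := \re w_j + i(|\im w_j| + \nu(w_j))$. Then for real $y$,
\begin{equation} |y - \widetilde w_j| \approx |y - w_j| + \nu(y), \qquad \mu(y) := |c_2| \prod_j |y - \widetilde w_j| \approx \nu(y)^{-2}. \label{mu} \end{equation}
If $c_2 = 0$, put $\mu := 0$. Let $\Omega$ be the list of all the $z_i$ and $\widetilde w_j$, and define
\[ \rho := \Big( R^{-2} + \sum_{\omega \in \Omega} |y - \omega|^{-2} \Big)^{-\frac12}, \qquad L := 1 + \mu \rho^2. \]
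Then $|\partial_y \rho| \leq 1$ and $\rho \leq |y - \omega|$ for all $\omega \in \Omega$. Property 1 and the upper bounds in property 2 now follow from \eqref{factor} and the Leibniz rule, since $|y - w_j| \lesssim |y - \widetilde w_j|$.

If $L$ is sufficiently large at a point $y$, then $\rho$ is much larger than $\nu(y)$, and so is every $|y - \widetilde w_j|$. By \eqref{mu} we then have $|y - w_j| \approx |y - \widetilde w_j|$ for all $j$, so that $|\phi_{yy}| \approx \mu \approx L \rho^{-2}$. This proves the rest of property 2.

For property 3, consider the finite set consisting of $0$ and the real parts of the elements of $\Omega$. Split $[-R,R]$ according to the nearest point $\alpha$ of this set and the sign of $y - \alpha$. On one of the resulting intervals put $t := |y - \alpha| \leq R$. For every $\omega \in \Omega$ we have $|y - \omega| \geq t$, and hence $|y - \omega| \approx t + |\alpha - \omega|$. Consequently
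\[ \rho \approx t + D_0, \qquad D_0 := \min \big( R, \min_{\omega \in \Omega} |\alpha - \omega| \big). \]

Suppose first that $D_0 = R$ or that $D_0 = |\alpha - z_i|$ for some $i$. We claim that $\rho$ is comparable to a single number $D$ on the part of the interval in the support of $a$. This is clear if $D_0 = R$. In the other case, $|h| \approx |c_1| \prod_k (t + |\alpha - z_k|)$, where every factor is increasing in $t$ and one of them is $t + D_0$, so the claim follows from $|h| \approx 1$. Taking for $D$ the supremum of $\rho$ on this part, we get $u = t/D \lesssim 1$, and property 3 holds.

Otherwise $D_0 = |\alpha - \widetilde w_j| \gtrsim \nu(\alpha)$ for some $j$. Then $\mu(y) \gtrsim \mu(\alpha) \gtrsim D_0^{-2}$, so $L \gtrsim (t + D_0)^2 D_0^{-2}$. Property 3 holds with $D := D_0$.
\end{proof}

We now split the Fourier transform of $e^{i\phi} a$ in the variable $y$. Let
\[ \Theta := \phi + \eta y, \qquad s := \partial_y \Theta, \qquad \sigma := \rho s, \qquad b := \big(1 - \zeta(L/C_0)\big) \, \zeta\big(\sigma/(c_0 L)\big), \]
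where $c_0$ is a small constant to be chosen in Section \ref{statsec}. On the support of $a$, Lemma \ref{scales} gives
\begin{equation} |\rho^i \partial_y^i \sigma| \lesssim |\sigma| + L, \qquad |\rho^i \partial_y^i b| \lesssim 1 \qquad (i \leq 2). \label{sigma} \end{equation}
Define
\[ F^{\rm s}(x,\eta) := \int e^{i\Theta} a b \, dy, \qquad F^{\rm n}(x,\eta) := \int e^{i\Theta} a (1-b) \, dy. \]
Fourier inversion in $y$ gives $e^{i\phi} a = m^{\rm s} + m^{\rm n}$, where $m^{\rm s} := (2\pi)^{-1} \int e^{-i\eta y} F^{\rm s} d\eta$ and $m^{\rm n}$ is defined likewise.

\subsection{Nonstationary Estimates}

On the support of $1 - b$, either $L \leq 2C_0$ or $|\sigma| \geq c_0 L$. In both cases
\begin{equation} L \lesssim 1 + |\sigma|. \label{nonstat} \end{equation}
Since $(1 - i \rho \sigma \partial_y) e^{i\Theta} = (1 + \sigma^2) e^{i\Theta}$, two integrations by parts give
\[ F^{\rm n} = \int e^{i\Theta} B \, dy, \qquad B := \mathcal D^2 \big( a(1-b) \big), \qquad \mathcal D g := \frac{g}{1 + \sigma^2} + i \, \partial_y \Big( \frac{\rho \sigma g}{1 + \sigma^2} \Big). \]
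By \eqref{sigma} and \eqref{nonstat}, each application of $\mathcal D$ gains a factor $(1 + |\sigma|)^{-1}$. Applying $s \partial_\eta$ does not worsen these bounds, because it sends $\partial_y^i \sigma$ to $s \, \partial_y^i \rho$, and because $\sigma/L$ is bounded on the support of $b$. Hence
\[ |B| + |s \, \partial_\eta B| \lesssim (1 + |\sigma|)^{-2}. \]

Put $\ell := \rho L^{-1/2}$. Property 2 of Lemma \ref{scales} gives $\ell^2 |\phi_{yy}| \lesssim 1$, and \eqref{nonstat} gives $1 + |\sigma| \gtrsim L^{1/2} (1 + \ell |s|)$ on the support of $B$. On each of the intervals in property 3, substitute $y = \alpha(x) \pm u D(x)$. The new integrand $DB$ satisfies
\[ D \big( |B| + |s \, \partial_\eta B| \big) \lesssim \frac{\rho}{(1+u) L} \, \frac{1}{(1 + \ell|s|)^2} \lesssim \frac{1}{(1+u)^2} \, \frac{\ell}{(1 + \ell |s|)^2}. \]

For fixed $u \geq 0$, let $\gamma := \alpha \pm uD$. Let $X$ be the set of $x$ for which $\gamma(x)$ lies in the given interval and $(x,\gamma(x))$ lies in the support of $a$. Then \eqref{curvehyp} holds on $X$, and a constant multiple of $(1+u)^2 D B(x,\gamma(x),\eta)$ satisfies \eqref{symbol}. All of these objects are tame, with $u$ as one of the parameters. So $m^{\rm n}$ is a bounded sum of integrals, against the measure $(1+u)^{-2} du$, of functions to which Proposition \ref{curveprop} applies uniformly. We conclude that
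\begin{equation} \|m^{\rm n}\|_\infty + \|m^{\rm n}\|_* \lesssim 1. \label{nsest} \end{equation}

\subsection{Stationary Estimates}
\label{statsec}

By \eqref{nsest}, the function $m^{\rm s} = e^{i\phi} a - m^{\rm n}$ is bounded. In view of \eqref{basic}, the proof of \eqref{goal2} will be complete once we show that
\begin{equation} |\widehat{m^{\rm s}}(\xi,\eta)| = \left| \int e^{i\xi x} F^{\rm s}(x,\eta) \, dx \right| \lesssim 1. \label{stest} \end{equation}

Fix $x$ and $\eta$, and let $y$ be in the support of $ab$. Then $L \geq C_0$ and $|s| \leq 2 c_0 L/\rho$ at $y$, while $|\partial_y s| \approx L/\rho^2$ on $[y - \rho/2, y + \rho/2]$. If $c_0$ is small, $s$ has exactly one zero $y_c$ in that interval, and $|y_c - y| \lesssim c_0 \rho$. Let $J$ be the interval with center $y_c$ and radius $\rho(x,y_c)/10$.

Since $\rho$ is $1$-Lipschitz, the intervals $J$ arising from distinct points $y_c$ are disjoint. For small $c_0$ their middle halves cover the support of $ab$. The points $y_c$ are isolated zeros of a tame function, so there are boundedly many of them, and when listed in increasing order they are tame functions of $(x,\eta)$. It suffices to treat one of them, with the sign $\pm$ of $\phi_{yy}(x,y_c)$ fixed.

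For the rest of the proof, $\rho$ and $L$ denote their values at $y_c$, and
\[ \Theta_c := \Theta(x,y_c,\eta), \qquad \beta := |\phi_{yy}(x,y_c)|^{-\frac12} \approx \rho L^{-\frac12}. \]
On $J$ use the Morse coordinate $v := \mathrm{sgn}(y - y_c) |\Theta - \Theta_c|^{1/2}$, which is tame. By Taylor's formula and property 2 of Lemma \ref{scales}, the map $(y - y_c)/\rho \mapsto v/L^{1/2}$ and its inverse are bounded in $C^3$. Therefore
\[ \int_J e^{i\Theta} ab \, dy = e^{i\Theta_c} \int e^{\pm i v^2} E(v) \, dv, \qquad E := ab \, \frac{dy}{dv}, \]
where $E$ is supported in $|v| \lesssim L^{1/2}$ and $|E^{(i)}| \lesssim \beta L^{-i/2}$ for $i \leq 2$.

Write $E(v) = E(0) + v E_1(v)$ and integrate by parts once:
\begin{equation} \int e^{\pm i v^2} E \, dv = \sqrt\pi \, e^{\pm i \pi/4} E(0) \pm \frac i2 \int e^{\pm i v^2} E_1'(v) \, dv. \label{morse} \end{equation}
We have $|E_1'| \leq \sup |E''| \lesssim \beta/L$ everywhere, and $E_1' = E(0)/v^2$ outside the support of $E$. Hence
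\[ |E(0)| \lesssim \beta, \qquad |E_1'(v)| \lesssim \frac{\beta}{L + v^2} \leq \frac{\beta}{1 + v^2}. \]

Now integrate in $x$, with $\xi$, $\eta$, and $v$ fixed. The phase is $\Psi := \Theta_c + \xi x$. Implicit differentiation of the equation $s = 0$ shows that, off a finite set,
\[ \Psi'' = \phi_{xx} - \frac{\phi_{xy}^2}{\phi_{yy}} = \frac{h}{\phi_{yy}} \qquad \text{at } (x,y_c). \]
Since $|h| \approx 1$ there, $|\Psi''|^{1/2} \approx \beta$. The amplitudes $E(0)$ and $(1+v^2) E_1'(v)$ are tame, and they are integrable in $x$ because $\beta \lesssim R$. Lemma \ref{vdc} therefore bounds the $x$-integral of the first term in \eqref{morse} by $O(1)$, and that of the second by $O(\int (1+v^2)^{-1} dv)$. This proves \eqref{stest}, and with it \eqref{goal}.

\section{Strichartz Estimates and Examples}
\label{conseq}

\subsection{Proof of Corollary \ref{strich}}

Choose a real $\chi$ equal to $1$ on $\{1 \leq |t| \leq 2\}$, and let $U_t$ be the multiplier operator with symbol $e^{it\Phi} \chi(H/\epsilon) \psi$. Let $2 < q_1 < 6$ and $\frac1{r_1} + \frac1{q_1} = \frac12$. By \eqref{multest}, the operator $U_t U_{t'}^*$ maps $L^{q_1'}$ to $L^{q_1}$ with norm $O((|t - t'| \epsilon^{1/2})^{-2/r_1})$. The $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality then give
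\begin{equation} \|U_t f\|_{L^{r_1} L^{q_1}} \lesssim \epsilon^{-\frac{1}{2r_1}} \|f\|_2. \label{cutstr} \end{equation}

For $\epsilon \in 2^{\mathbb Z}$, let $f_\epsilon$ be the part of $f$ with frequencies in $\{\epsilon \leq |H| < 2\epsilon\}$, and put $u_\epsilon := |H(D)|^{1/(2r)} \psi(D) e^{it\Phi(D)} f_\epsilon$. By \eqref{cutstr},
\[ \|u_\epsilon\|_{L^{r_1} L^{q_1}} \lesssim \epsilon^{\frac1{2r} - \frac1{2r_1}} \|f_\epsilon\|_2. \]
Fix a small $\varsigma > 0$. For $\epsilon \leq \epsilon'$, use this bound with $\frac1{r_1} = \frac1r - \varsigma$ for $u_\epsilon$ and with $\frac1{r_1} = \frac1r + \varsigma$ for $u_{\epsilon'}$. H\"older's inequality gives
\[ \|u_\epsilon u_{\epsilon'}\|_{L^{r/2} L^{q/2}} \lesssim (\epsilon/\epsilon')^{\frac\varsigma2} \|f_\epsilon\|_2 \|f_{\epsilon'}\|_2. \]
Since $q, r > 2$, the triangle inequality and Schur's test now yield
\[ \Big\| \sum_\epsilon u_\epsilon \Big\|_{L^r L^q}^2 \leq \sum_{\epsilon,\epsilon'} \|u_\epsilon u_{\epsilon'}\|_{L^{r/2} L^{q/2}} \lesssim \sum_\epsilon \|f_\epsilon\|_2^2 \lesssim \|f\|_2^2, \]
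which is \eqref{strichest}.

\subsection{Sharpness}

All the sharpness assertions come from Gressman's example $\Phi = (y + x^2)^2$, for which $H = 8(y + x^2)$. Take a nonzero $\chi \geq 0$ supported in $[1,2]$, take $\psi \geq 0$ with $\psi(0) > 0$, and let $\lambda = \epsilon^{-2}$. Then $\kappa = \epsilon^{-3/2}$, and $0 \leq \lambda \Phi \leq \frac1{16}$ on the support of $m$. So for any fixed Schwartz function $G \geq 0$ with $G(0) > 0$,
\begin{equation} \re \int m G \gtrsim \epsilon \qquad \text{as } \epsilon \to 0^+. \label{lower} \end{equation}

Test \eqref{convest} and \eqref{multest} on Gaussians. By \eqref{lower}, the first requires $\epsilon \lesssim \epsilon^{3/p'}$, that is, $p \leq \frac32$. The second requires $\epsilon \lesssim \epsilon^{(3/2)(2/p - 1)}$, that is, $p \geq \frac65$. Similarly, if $m = m_0 + m_1$ with $\|m_0\|_\infty \leq \delta := c\epsilon$ for a small constant $c$, then \eqref{lower} forces
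\[ \|\widehat{m_1}\|_\infty \gtrsim \epsilon \approx \delta^{-\frac12} \kappa^{-1}. \]
This completes the proofs of Theorems \ref{mainthm} and \ref{lpthm}.

The example also shows how badly \eqref{naive} can fail. In setting (A), apply \eqref{na} and \eqref{goal} to modulations of a bump function equal to $1$ on the support of $\psi$. This gives
\[ \|\widehat m\|_\infty \lesssim \lambda^{-\frac23} \epsilon^{-\frac13} \]
for every analytic phase, and by \eqref{lower} the example attains this bound when $\lambda = \epsilon^{-2}$.

Finally, in $n$ variables the phase $(x_n + |x'|^2)^2$ has Hessian determinant equal to a constant multiple of $(x_n + |x'|^2)^{n-1}$. The same computation shows that nothing better than $\delta^{-(n-1)/2} \lambda^{-n/2} \epsilon^{-1/2}$ can hold in \eqref{mainest}. It also shows that the analogues of \eqref{convest} and \eqref{multest} require $p' \geq n+1$ and $p' \leq 2(n+1)/(n-1)$ respectively. Our proof does not extend directly. It relies on the fact that the bad frequencies $\eta$ are removed with only one integration remaining, while the removed piece is estimated in $L^\infty$ by taking absolute values. With three or more variables, one of these two features is lost.

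\begin{thebibliography}{99}

\bibitem{bgzz} S. Basu, S. Guo, R. Zhang, and P. Zorin-Kranich, \emph{A stationary set method for estimating oscillatory integrals}, arXiv:2103.08844.

\bibitem{ckz} A. Carbery, C. Kenig, and S. Ziesler, \emph{Restriction for homogeneous polynomial surfaces in $\R^3$}, arXiv:1108.4123.

\bibitem{cdmm} M. Cowling, S. Disney, G. Mauceri, and D. M\"uller, \emph{Damping oscillatory integrals}, Invent. Math. 101 (1990).

\bibitem{vdd} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).

\bibitem{gressman} P. T. Gressman, \emph{Damping oscillatory integrals by the Hessian determinant via Schr\"odinger}, arXiv:1411.4680.

\bibitem{im} I. A. Ikromov and D. M\"uller, \emph{Fourier restriction for hypersurfaces in three dimensions and Newton polyhedra}, Annals of Mathematics Studies 194, Princeton University Press, 2016.

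\bibitem{kpv} C. Kenig, G. Ponce, and L. Vega, \emph{Oscillatory integrals and regularity of dispersive equations}, Indiana Univ. Math. J. 40 (1991).

\bibitem{lo} S. Lee and S. Oh, \emph{Damping oscillatory integrals of convex analytic functions}, preprint, 2025.

\bibitem{li} J. Li, \emph{$L^2$ affine Fourier restriction theorems for smooth surfaces in $\R^3$}, arXiv:2210.15015.

\bibitem{lr} J.-M. Lion and J.-P. Rolin, \emph{Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles}, Ann. Inst. Fourier 47 (1997).

\bibitem{palle} L. Palle, \emph{Strichartz estimates for mixed homogeneous surfaces in three dimensions}, arXiv:2004.07751.

\bibitem{ps} D. H. Phong and E. M. Stein, \emph{The Newton polyhedron and oscillatory integral operators}, Acta Math. 179 (1997).

\bibitem{pss} D. H. Phong, E. M. Stein, and J. Sturm, \emph{Multilinear level set operators, oscillatory integral operators, and Newton polyhedra}, Math. Ann. 319 (2001).

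\bibitem{ss} C. D. Sogge and E. M. Stein, \emph{Averages of functions over hypersurfaces in $\R^n$}, Invent. Math. 82 (1985).

\bibitem{stein} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

\bibitem{tomas} P. A. Tomas, \emph{A restriction theorem for the Fourier transform}, Bull. Amer. Math. Soc. 81 (1975).

\end{thebibliography}
\end{document}
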